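\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Temp}{Temp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}

\begin{document}

\title{Plancherel formula on the inner forms of $GL_p\times GL_q\backslash GL_{p+q}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X=H\bs G$ be a spherical variety over a local field $F$, carrying an invariant measure. Sakellaridis and Venkatesh attach to it a dual group $\check G_X$ and a morphism $\check G_X\times SL_2\to\check G$. They predict \cite[Conjecture 16.2.2]{SV} that $L^2(X)$ is a direct integral over the tempered parameters with values in $\check G_X$. Each fibre should be a multiplicity-free, possibly empty, sum of members of the corresponding packet of $G$.

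For $X=GL_p\times GL_q\bs GL_{p+q}$ with $p\le q$, the dual group is $Sp_{2p}$. Duhamel \cite{Du} proved the prediction when $p=q$ and $F$ is non-archimedean of characteristic zero. We determine the spectrum for all $p$ and $q$, over every local field of characteristic zero, for every inner form, and for every unitary character of the subgroup.

Let $D$ be a central division algebra of degree $d$ over $F$, and put $G_N=GL_N(D)$. Characters of $F^\times$ are viewed as characters of $G_N$ through the reduced norm, and $\nu$ is the absolute value. Given a unitary character $\eta$ of $F^\times$, we write $\tau^*=\tau^\vee\otimes\eta$. Consider the tempered representations
\begin{equation}\label{shape}
\pi=\tau_1\times\tau_1^*\times\dots\times\tau_a\times\tau_a^*\times\delta_1\times\dots\times\delta_b,
\qquad \delta_j\simeq\delta_j^*,
\end{equation}
whose $2a+b$ factors are pairwise non-isomorphic discrete series. Replacing $\tau_i$ by $\tau_i\nu^{\lambda_i}$, with $\lambda_i\in i\R$, gives local coordinates on the set of such representations. We put $d\pi=\prod_{i=1}^a|d\lambda_i|/2\pi$. A Langlands parameter is \emph{$\eta$-symplectic} if it preserves a symplectic form up to the similitude character $\eta$.

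\begin{theorem}\label{thm1}
Let $F$ be a local field of characteristic zero and let $1\le p\le q$. Let $\chi_1,\chi_2$ be unitary characters of $F^\times$, and $\eta=\chi_1\chi_2$. Let $\T$ be the set of representations \eqref{shape} of $G_{2p}$ in which each $\delta_j$ is a representation of some $G_k$ with $k$ even and has an $\eta$-symplectic parameter. Then
\[
L^2(G_p\times G_q\bs G_{p+q},\chi_1\otimes\chi_2)\simeq\int^\oplus_{\T}\pi\times\chi_2\;d\pi,
\]
where $\chi_2$ is viewed as a character of $G_{q-p}$ on the right.
\end{theorem}

For $D=F$ the parity condition is automatic, and $\T$ has full measure among the tempered $\eta$-symplectic parameters. If also $\eta=1$, these are the tempered parameters of $SO(2p+1)$, and we recover Duhamel's theorem. For $D\ne F$ the parity condition matters. If $\delta_1\not\simeq\delta_2$ are representations of $D^\times$ with symplectic parameters, then $\delta_1\times\delta_2$ has a discrete parameter in $Sp_{2d}$ but does not occur in $L^2(G_1\times G_1\bs G_2)$.

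We deduce Theorem \ref{thm1} from an explicit formula, which also covers the forms with a non-split subgroup, such as $GL_n(E)\bs GL_{2n}(F)$. Let $E$ be a quadratic \'etale $F$-algebra, embedded in $M_N(D)$ so that $D^N$ is free over $E$. Let $B$ be its centralizer, and put $G=G_N$ and $H=H_N=B^\times$. Let $\chi$ be a unitary character of $E^\times$, viewed on $H$ through the reduced norm $B\to E$, and put $\eta=\chi|_{F^\times}$. A representation $\pi$ of $G$ is \emph{distinguished} if $\Hom_H(\pi,\chi)\neq0$. For $f\in C_c^\infty(G)$ let
\[
\varphi_f(g)=\int_Hf(hg)\chi(h)^{-1}dh .
\]
The Plancherel density $\mu_G$ of $G$ is normalized in Section \ref{measures}, and $K$ is a maximal compact subgroup of $G$.

\begin{theorem}\label{thm2}
Let $F$ be a local field of characteristic different from $2$. Let $\T$ be the set of representations \eqref{shape} of $G$ in which every $\delta_j$ is distinguished. Choose $\Phi\in C_c^\infty(B)$ with $\Phi(0)=1$.
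\begin{enumerate}
\item For $\pi\in\T$ the limit
\[
\alpha_\pi(v,w)=\lim_{s\to0^+}s^{a+b}\int_H(\pi(h)v,w)\,\chi(h)^{-1}\Phi(h)\nu(h)^{s/2}dh
\]
exists and does not depend on $\Phi$. For almost all $\pi$ it equals $\ell_\pi(v)\overline{\ell_\pi(w)}$ for a non-zero $\ell_\pi\in\Hom_H(\pi,\chi)$.
\item For $K$-finite $f_1,f_2\in C_c^\infty(G)$,
\[
(\varphi_{f_1},\varphi_{f_2})=\int_\T\sum_v\alpha_\pi\big(\pi(\bar f_2)v,\pi(\bar f_1)v\big)\,2^{-b}\mu_G(\pi)\,d\pi,
\]
where $v$ runs over an orthonormal basis of $\pi$.
\item We have $L^2(H\bs G,\chi)\simeq\int^\oplus_\T\pi\,d\pi$. In particular, the relative discrete series are exactly the products of pairwise non-isomorphic distinguished discrete series.
\end{enumerate}
\end{theorem}

Along the way we prove the following.

\begin{theorem}\label{thm3}
Let $F$ be non-archimedean of characteristic different from $2$, and let $\delta$ be a discrete series of $G$.
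\begin{enumerate}
\item We have $\dim\Hom_H(\delta,\chi)\le1$. If $\delta$ is distinguished, then $\delta\simeq\delta^*$.
\item If $F$ has characteristic zero and $E=F\times F$, then $\delta$ is distinguished if and only if its parameter is $\eta$-symplectic.
\end{enumerate}
\end{theorem}

Let us compare with earlier work. Over archimedean fields there is a Plancherel theorem for all symmetric spaces \cite{De1,BS}. With the known discrete series it gives abstract decompositions in principle, so there our main contribution is the explicit formula. Over non-archimedean fields the general theory \cite{SV,De2} reduces the problem to the relative discrete series but does not determine them. I know of no earlier determination of the non-archimedean spectrum when $D\neq F$, when $\eta$ is not a square, or when $E$ is a field.

Multiplicity one is known for all irreducible representations when $E$ is split \cite{LLX}, when $\chi=1$ \cite{BM}, and when $d\le2$ \cite{Lu}. We do not use these results. Beuzart-Plessis and Wan \cite[Section 6]{BW} proved the analogue of Theorem \ref{thm3}(2) for Shalika models when $\eta$ is a square.

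The general plan is that of Beuzart-Plessis \cite{BP}, also followed in \cite{Du}: regularize the integral over $H$, expand it by the Plancherel formula of $G$, and pass to the limit. Their regularization uses Whittaker models, and their functional equations are not available on inner forms. We use integrals of Godement--Jacquet type over $B$ instead, and locate their poles directly. The limit is then computed only at regular points, since positivity and a scaling argument show that the other points carry no mass. Our use of $\delta\times\delta$ to prove Theorem \ref{thm3}(1) is suggested by the link between distinction and poles of intertwining periods \cite{MOY}.

Section \ref{gamma} treats twisted Shalika models of discrete series of $GL_{2n}(F)$, and is needed only for Theorems \ref{thm1} and \ref{thm3}(2). Section \ref{zeta} studies the integrals over $B$, and Section \ref{limit} computes the spectral limit. The theorems are proved in Section \ref{plancherel}.

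\subsection{Notation}
From now on $\operatorname{char}F\ne2$, and $\psi$ is a non-trivial additive character of $F$. We write $E=F[\iota]$ with $\iota^2\in F^\times$. We put $\Lambda=\R_{>0}$ if $F$ is archimedean, and $\Lambda=\varpi_F^{\mathbb Z}$ otherwise. In the archimedean case smooth representations are Casselman--Wallach representations, and linear forms are continuous. Discrete series are unitary. Parabolic induction is normalized, and $\Delta_P$ is the modulus character of $P$.

An integer $k$ is \emph{admissible} if $E$ embeds in $M_k(D)$ as above. The pair $(G_k,H_k)$ is then unique up to conjugacy. For other $k$, no representation of $G_k$ is called distinguished.

The irreducible tempered representations of $G_N$ are the products $\pi=\sigma_1\times\dots\times\sigma_r$ of discrete series $\sigma_i$ of groups $G_{N_i}$ \cite{DKV,Ba}. The $\sigma_i$ are unique up to order, and we call them the \emph{blocks} of $\pi$. For $\lambda\in\C^r$ we put $\pi_\lambda=\sigma_1\nu^{\lambda_1}\times\dots\times\sigma_r\nu^{\lambda_r}$, realized on a space independent of $\lambda$, and $\one=(1,\dots,1)$. For $I\subset\{1,\dots,r\}$, let $\pi_I$ be the product of the $\sigma_i$ with $i\in I$. It is a representation of $G_{N_I}$, with central character $\omega_I$.

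The Shalika subgroup $S=S_k\subset G_{2k}$ consists of the matrices $\left(\begin{smallmatrix}g&Xg\\0&g\end{smallmatrix}\right)$. It has the character $\theta=\eta(g)\psi(\operatorname{Trd}X)$.

\subsection{Measures}\label{measures}
Fix Haar measures on $G$ and $H$, and give $H\bs G$ the quotient measure. We recall Harish-Chandra's Plancherel theorem \cite{HC,Wa}. Let $\mathcal C(G)$ be the Schwartz space, $f^\vee(g)=f(g^{-1})$ and $f_\pi(g)=\Tr(\pi(g)\pi(f^\vee))$. Then $f=\int_{\Temp(G)}f_\pi\,d\mu_G(\pi)$ for $f\in\mathcal C(G)$.

Near $\pi$, the measure $d\mu_G$ is the image of $|W_\pi|^{-1}\mu_G(\pi_\lambda)\,d\lambda$. Here $d\lambda=\prod|d\lambda_i|/2\pi$ on $i\R^r$, the group $W_\pi$ consists of the permutations preserving the blocks, and
\begin{equation}\label{mu}
\mu_G(\pi_\lambda)=\mu_1(\lambda)\prod_{i<j,\ \sigma_i\simeq\sigma_j}|\lambda_i-\lambda_j|^2
\end{equation}
with $\mu_1$ smooth and positive near $0$. Accordingly, the standard intertwining operator on $\sigma_1\nu^{\lambda_1}\times\sigma_2\nu^{\lambda_2}$ is regular and invertible at $\lambda=0$ if $\sigma_1\not\simeq\sigma_2$. Otherwise it has a simple pole along $\lambda_1=\lambda_2$, with invertible residue.

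Let $f\in\mathcal C(G)$ be $K$-finite, and let $\zeta\in C_c(\Temp(G))$ be smooth in the coordinates $\lambda$. Then $f_\zeta=\int\zeta(\pi)f_\pi\,d\mu_G(\pi)$ lies in $\mathcal C(G)$, and $(f_\zeta)_\pi=\zeta(\pi)f_\pi$. Moreover $f_\zeta\to f$ in $\mathcal C(G)$ along a suitable sequence of $\zeta$ increasing to $1$.

\subsection{Results}
We now rewrite Theorem \ref{thm2} in terms of the dual group, in characteristic zero. Let $\phi=\phi_\pi$ be the parameter of $\pi$, and let $\gamma^*$ denote the first non-zero Taylor coefficient of a $\gamma$-factor at $s=0$. For a suitable Haar measure on $G$, one has $\mu_G(\pi)=|\gamma^*(\phi\otimes\phi^\vee,\psi)|$ whenever the blocks of $\pi$ are distinct. See \cite[Proposition 2.13.2]{BP} for $D=F$, and \cite{AP,HII} for the inner forms.

Let $E$ be split, $Nd=2n$ and $\pi\in\T$. By Theorem \ref{thm1}, $\phi$ is $\eta$-symplectic. Hence $\phi\otimes\phi^\vee$ is the sum of $\wedge^2\phi\otimes\eta^{-1}$ and of the adjoint representation $\mathrm{Ad}\,\phi$ on $\mathfrak{sp}_{2n}$. The $\gamma$-factor of the first summand vanishes to order $a+b$ at $0$. The component group $S_\phi$ of the centralizer of $\phi$ in $Sp_{2n}(\C)$ has order $2^b$. We obtain the following.

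\begin{corollary}
Let $\operatorname{char}F=0$ and $E=F\times F$. Theorem \ref{thm2}(2) remains true if $s^{a+b}$ is replaced by $|\gamma(s,\wedge^2\phi\otimes\eta^{-1},\psi)|$ in the definition of $\alpha_\pi$, and the measure $2^{-b}\mu_G(\pi)d\pi$ is replaced by
\[
\frac{|\gamma^*(\mathrm{Ad}\,\phi,\psi)|}{|S_\phi|}\,d\pi .
\]
\end{corollary}

For $\eta=1$ this is the measure coming from $SO(2n+1)$ that appears in \cite{Du}.

When $E$ is a field, Theorem \ref{thm2} holds for every $\chi$. To express it through parameters one needs the list of distinguished discrete series. Prasad and Takloo-Bighash \cite{PT} conjecture that a discrete series $\delta$ of $G_k$ is distinguished exactly when $\phi_\delta$ is $\eta$-symplectic and
\[
\epsilon(\tfrac12,\phi_\delta\otimes\Ind_E^F\chi^{-1})=(-1)^k(\omega_{E/F}\,\eta)(-1)^{kd/2}.
\]
This is classical for $F=\R$. It is known for $\chi=1$ in characteristic zero and odd residue characteristic \cite{Xu,Se,SX}. In these cases our description by parameters is complete. We do not prove the conjecture in the remaining cases.

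\section{Exterior square $\gamma$-factors}\label{gamma}

In this section $F$ is non-archimedean of characteristic zero, and $G=GL_{2n}(F)$.

\begin{proposition}\label{shalika}
A discrete series $\delta$ of $G$ satisfies $\Hom_S(\delta,\theta)\ne0$ if and only if $\phi_\delta$ is $\eta$-symplectic.
\end{proposition}

The proof carries arguments of Kewat \cite{Ke} and Matringe \cite{Ma}, and the globalization of \cite[Section 2]{Du}, over to arbitrary $\eta$.

\subsection{Preliminaries}
Let $e_1,\dots,e_n,e_1',\dots,e_n'$ be the standard basis. Let $U_0$ be the upper triangular unipotent subgroup for the ordering $e_1,e_1',e_2,e_2',\dots$, and let $Q=Q_{2n}$ be the mirabolic subgroup, which fixes the last coordinate. For a $\psi$-Whittaker function $W$ of a generic representation and $\xi\in\mathcal S(F^n)$, put
\[
J(s,W,\xi)=\int_{S\cap U_0\bs S}W(h)\theta(h)^{-1}\xi(h)\nu(h)^{s/2}dh,
\]
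where $\xi(h)$ is the value of $\xi$ at the last row of $g$. Let $\tilde J$ be the same integral for the contragredient, $\eta^{-1}$ and $\psi^{-1}$. We use the following facts.

\begin{enumerate}
\item[(J1)] Over any local field of characteristic zero, these integrals converge for large $\operatorname{Re}s$ and are not all zero. In the non-archimedean case they are rational in $q_F^{-s}$ \cite{JS}. For tempered representations they converge absolutely when $\operatorname{Re}s>0$ \cite[Section 2]{Du}; the unitary twist does not affect this.
\item[(J2)] Let $W\mapsto W'$ be the bijection given by $g\mapsto{}^tg^{-1}$ and the appropriate Weyl elements. The global integral attached to a cuspidal representation and a Hecke character is Eulerian and satisfies $\tilde J(1-s,W',\hat\xi)=J(s,W,\xi)$. Its unramified factors are those of the twisted exterior square $L$-function \cite{JS}.
\item[(J3)] For generic representations over archimedean fields, and for principal series over non-archimedean fields, the integrals continue meromorphically and satisfy
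\[
\tilde J(1-s,W',\hat\xi)=\gamma(s,\wedge^2\phi\otimes\eta^{-1},\psi)J(s,W,\xi)
\]
up to a sign \cite[Theorem 1.1]{JLST}.
\end{enumerate}

Let $\delta_c\subset\delta$ be the space of Whittaker functions whose restriction to $Q$ has compact support modulo $U_0$.

\begin{lemma}\label{mirabolic}
If $\operatorname{Re}t\le\frac12$, then $\Hom_{S\cap Q}(\delta,\theta\nu^t)$ has dimension at most one, and its non-zero elements do not vanish on $\delta_c$.
\end{lemma}

\begin{proof}
We use the normalized functors $\Phi^-,\Psi^-$ of \cite{BZ}. For a smooth representation $\tau$ of $Q_{2k}$, put $\mathcal H_k(\tau)=\Hom_{S_k\cap Q_{2k}}(\tau,\theta\nu^t)$. Let $k\ge2$, and view $\tau$ as the space of compactly supported sections of a sheaf on the dual of the unipotent radical $U$ of $Q_{2k}$.

An element of $\mathcal H_k(\tau)$ is supported on the characters that agree with $\theta$ on $U\cap S_k$. These are given by the linear forms $e_k^*+\sum_{j<k}y_je_j'^*$, which make up one orbit of $S_k\cap Q_{2k}$. Frobenius reciprocity gives a linear form on the fibre $\Phi^-\tau$ at $e_k^*$, which is a representation of the stabilizer $Q_{2k-1}$ of $e_k^*$. This form is invariant under the maps $e_k\mapsto e_k+\sum_{i<k}u_ie_i$. It transforms under $S_{k-1}$ by $\theta\nu^t$, because the Jacobian $\nu^{1/2}$ of the orbit cancels the normalizing factor of $\Phi^-$.

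Repeat the argument with the unipotent radical of $Q_{2k-1}$. The support now lies in the space of forms $\sum_{j<k}y_je_j'^*$, on which $S_{k-1}$ has two orbits. The origin contributes
\[
\Hom_{S_{k-1}}(\Psi^-\Phi^-\tau,\theta\nu^{t-1/2}).
\]
By the same cancellation, the open orbit contributes $\mathcal H_{k-1}(\Phi^-\Phi^-\tau)$.

Apply this repeatedly, starting from $\delta$ or from $\delta/\delta_c$. The origin never contributes, since the central characters of the derivatives $\delta^{(j)}$, $0<j<2n$, have positive real exponents \cite[Section 9]{Ze}. So $\mathcal H_n$ embeds in the dual of the top derivative. That derivative has dimension one for $\delta$ and is zero for $\delta/\delta_c$.
\end{proof}

\subsection{$\gamma$-factors}
Put $\gamma(s)=\gamma(s,\wedge^2\phi_\delta\otimes\eta^{-1},\psi)$.

\begin{lemma}\label{fe}
There is a constant $c\neq0$ such that $\tilde J(1-s,W',\hat\xi)=c\,\gamma(s)J(s,W,\xi)$ for all $W$ in the Whittaker model of $\delta$ and all $\xi$.
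\end{lemma}

\begin{proof}
Realize $F$ as the completion of a number field at a place $v_0$, and extend $\eta$ to a unitary Hecke character. Choose a finite place $v_1$ of another residue characteristic. By \cite[Theorem 3.7.1]{BP}, every non-empty open subset of $\Temp(G)$ contains the $v_0$-component of a cuspidal representation $\Pi$ that is unramified at all finite places other than $v_0,v_1$. The unitary unramified twists of $\delta$ form an open set. After twisting $\Pi$ we may therefore assume $\Pi_{v_0}=\delta$.

Compare (J2) with Shahidi's functional equation for the twisted exterior square \cite{Sh}, whose local factors are the Artin factors \cite{She}. By (J3), all places other than $v_0,v_1$ cancel up to sign. Fix data at $v_1$ with non-zero integral. We obtain
\[
\tilde J(1-s,W',\hat\xi)=c(s)\gamma(s)J(s,W,\xi),
\]
where $c(s)$ is a non-zero rational function of $q_{v_1}^{-s}$ that does not depend on $W,\xi$. By (J1) it is also a rational function of $q_{v_0}^{-s}$. It has two incommensurable periods, so it is constant. Changing the additive character multiplies $c$ only by a function of the form $AB^s$, so we may take for $\psi$ the $v_0$-component of a global character; only the order of $\gamma(s)$ at $s=1$ is used below.
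\end{proof}

\begin{proof}[Proof of Proposition \ref{shalika}]
Put $\beta_s(W)=\int_{S\cap U_0\bs S\cap Q}W\theta^{-1}\nu^{(s-1)/2}$. For $x\in F^n\setminus\{0\}$, choose $h_x\in S$ such that $g$ has last row $x$. Then
\begin{equation}\label{Jbeta}
J(s,W,\xi)=\int_{F^n}\beta_s(\delta(h_x)W)\,\theta(h_x)^{-1}\nu(h_x)^{(s-1)/2}\xi(x)\,dx .
\end{equation}
Hence $\beta_s$ is rational in $q_F^{-s}$, and it lies in $\Hom_{S\cap Q}(\delta,\theta\nu^{(1-s)/2})$.

The map $S\cap U_0\bs S\cap Q\to U_0\bs Q$ is a closed embedding, by \cite[Section 5, Propositions 4 and 5]{JS}. So on $\delta_c$ the form $\beta_s$ is entire and never zero. Apply Lemma \ref{mirabolic} to its leading Laurent coefficient: for $\operatorname{Re}s\ge0$, the form $\beta_s$ is regular and spans the above space. By \eqref{Jbeta} for $\delta^\vee$, the integrals $\tilde J(1-s,W',\hat\xi)$ with $\hat\xi(0)=0$ are regular at $s=1$, and not all of them vanish there.

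Lemma \ref{fe} now shows that $\gamma(s)$ has a pole at $s=1$ if and only if $J(1,W,\xi)=0$ whenever $\hat\xi(0)=0$. In that case $J(1,W,\xi)=\ell(W)\hat\xi(0)$, and $\ell$ is a non-zero element of $\Hom_S(\delta,\theta)$. Conversely, a non-zero element of this space is a multiple of $\beta_1$, and \eqref{Jbeta} then gives $J(1,W,\xi)=\beta_1(W)\hat\xi(0)$.

Finally, $\gamma(s)$ has a pole at $1$ exactly when $\wedge^2\phi_\delta\otimes\eta^{-1}$ contains the trivial representation.
\end{proof}

\section{Zeta integrals of matrix coefficients}\label{zeta}

We return to the setting of Theorem \ref{thm2}. For $\pi=\sigma_1\times\dots\times\sigma_r$ tempered, $v\in\pi$, $w\in\pi^\vee$ and $\Phi\in C_c^\infty(B)$, put
\[
Z_\pi(\lambda;v,w,\Phi)=\int_H\langle\pi_\lambda(h)v,w\rangle\chi(h)^{-1}\Phi(h)\,dh .
\]
The integral in Theorem \ref{thm2} is $Z_\pi(\frac s2\one)$.

\subsection{Preliminaries}

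\subsubsection{Cartan decomposition}
Write $V=D^N=V_1\oplus\dots\oplus V_l$ as a sum of simple $E\otimes D$-modules. Let $K_H\subset K$ be maximal compact subgroups of $H$ and $G$ adapted to this decomposition. In the archimedean case let $\varpi(x)=e^{-x}$ for $x\in\R$. Otherwise let $\varpi(x)$, for $x\in\mathbb Z$, be the $x$-th power of a uniformizer of the division algebra $\operatorname{End}_{E\otimes D}V_i$. A suitable power of this uniformizer is a power of $\varpi_F$ times a unit arbitrarily close to $1$.

Let $\ba(x)\in H$ act on $V_i$ by $\varpi(x_i+\dots+x_l)$. Thus $x_k$ contracts $V_{\le k}=V_1\oplus\dots\oplus V_k$. For $A\subset\{1,\dots,l\}$, let $P_A$ be the stabilizer in $G$ of the $V_{\le k}$ with $k\in A$, and let $M_A$ be its Levi subgroup. Write $P_0$ for the smallest of these parabolic subgroups. The Cartan decomposition of $H$ gives
\begin{equation}\label{cartan}
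\int_Hf=\sum\int_{x_1,\dots,x_{l-1}\ge0}\varrho(x)\Delta_{P_0}^{-1/2}(\ba(x))\int_{K_H\times K_H}f(k_1^{-1}\ba(x)k_2)\,dk\,dx,
\end{equation}
where the sum is over the orderings of the $V_i$.

Here $\varrho(x)=e^{-\sum\epsilon_kx_k}\varrho_0(x)$. In the archimedean case $\varrho_0$ is a polynomial in $e^{-x_1},\dots,e^{-x_{l-1}}$. Otherwise it depends only on which of $x_1,\dots,x_{l-1}$ vanish. The number $\epsilon_k$ is a positive multiple of
\[
\dim\mathfrak u_k-2\dim(\mathfrak u_k\cap\mathfrak h),
\]
where $\mathfrak u_k$ is the nilradical of $P_{\{k\}}$. This difference is $0$ if $E$ is a field. If $E$ is split and the two eigenspaces of $\iota$ in $V_{\le k}$ have dimensions $i$ and $j$, it is $d^2(i-j)^2$.

Thus $\epsilon_k\ge0$, with equality exactly when $V_{\le k}$ is free over $E$. In that case, if $k<l$, the limit of $\varrho$ as $x_k\to\infty$ is a positive constant times the product of the functions $\varrho$ for $V_{\le k}$ and $V_{>k}$.

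Harish-Chandra's function satisfies $\Xi(\ba(x))\ll\Delta_{P_0}^{1/2}(\ba(x))(1+|x|)^C$ on this domain. Hence $f\mapsto\int_H|f|$ is continuous on $\mathcal C(G)$, and $\int_H\Xi\,|\Phi|\nu^{s}<\infty$ for $s>0$. In particular $Z_\pi(\lambda+s\one)$ converges for $\lambda\in i\R^r$ and $\operatorname{Re}s>0$.

\subsubsection{Constant terms}
We say that $\pi$ is \emph{in general position} if $\omega_I/\omega_J$ has infinite order on $\Lambda$ whenever $I\ne J$ and $N_I=N_J$. Let $c(g)=\langle\pi(g)v,w\rangle$ with $v,w$ $K$-finite. Let $c_A$ be its weak constant term along $P_A$, and put $\tilde c_A(x)=(\Delta_{P_0\cap M_A}^{-1/2}c_A)(\ba(x))$. We use two standard facts; see \cite{HC}, \cite[Sections III and V]{Wa} and \cite[Section 7]{Ar}.

\begin{enumerate}
\item[(C1)] On the domain of \eqref{cartan}, each $\tilde c_A$ has polynomial growth. For $k\notin A$ and some $\epsilon>0$,
\[
|\tilde c_A(x)-\tilde c_{A\cup\{k\}}(x)|\ll(1+|x|)^Ce^{-\epsilon x_k}.
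\]
\item[(C2)] Let $\pi$ be in general position. Then $c_A$ is a finite sum of matrix coefficients of the tempered representations of $M_A$ obtained by distributing the blocks among its factors. Suppose that $P=P_{\{k\}}$, $\dim V_{\le k}=N_I$, and $\pi$ is realized as $\Ind_P^G\rho$ with $\rho=\pi_I\otimes\pi_{I^c}$. Then the $\rho$-component of $c_{\{k\}}$ is a positive constant times $\langle\rho(m)v(1),(\mathcal Jw)(1)\rangle$. Here $\mathcal J:\Ind_P^G\rho^\vee\to\Ind_{\bar P}^G\rho^\vee$ is the standard intertwining operator.
\end{enumerate}

\subsubsection{Distinction in families}

\begin{lemma}\label{generic}
Let $r\ge2$. For almost all $\lambda\in i\R^r$ with $\sum N_i\lambda_i=0$, the space $\Hom_H(\pi_\lambda,\chi)$ has dimension at most one. It is zero for almost all such $\lambda$, unless $r=2$ and $\sigma_2\simeq\sigma_1^*$.
\end{lemma}

\begin{proof}
The group $H$ has finitely many orbits on the flags of type $(N_1,\dots,N_r)$. The stabilizer of such a flag in $G$ contains a maximal split torus normalized by $\iota$ \cite{HW}. Hence there is a decomposition $V=\bigoplus V_{ij}$ such that $\iota V_{ij}=V_{ji}$ and the $i$-th graded piece of the flag is $\bigoplus_jV_{ij}$. Let $M$ be the corresponding Levi subgroup.

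The stabilizer of the flag in $H$ contains the scalars acting on $V_{ij}+V_{ji}$. Its image in $M$ contains the unipotent radical of a parabolic subgroup of $M$ with Levi factor $\prod GL(V_{ij})$. Indeed, if $X$ lies in the corresponding nilradical, then $1+X+\iota X\iota^{-1}$ lifts $1+X$.

We apply Bruhat's theory \cite{Br}; see \cite{Of} in the non-archimedean case. The orbit can support an equivariant form only if the above scalars have a prescribed exponent on the corresponding Jacquet module of $\bigotimes\sigma_i\nu^{\lambda_i}$. The prescribed exponents lie in a countable set independent of $\lambda$; in the archimedean case this set accounts for the normal derivatives. So $\lambda_i+\lambda_j$ lies in a fixed countable set whenever $V_{ij}\ne0$.

Outside a null set of $\lambda$, each such form $\lambda_i+\lambda_j$ must then be proportional to $\sum N_k\lambda_k$. This forces $r=2$ and $V_{11}=V_{22}=0$, so that $V=W\oplus\iota W$ with $W=V_{12}$. These $W$ form one open orbit, whose stabilizer is $GL(W)$. Its contribution is $\Hom_{GL(W)}(\sigma_1\otimes\sigma_2,\eta)$.
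\end{proof}

\subsection{Meromorphic continuation}

\begin{lemma}\label{mero}
The function $Z_\pi(\lambda;v,w,\Phi)$ extends meromorphically to $\C^r$. Its poles lie on a locally finite family of affine hyperplanes, which have real directions and are transversal to $\one$. In the archimedean case the continuation takes values in the continuous forms in $(v,w)$.
\end{lemma}

\begin{proof}
The integral converges at $\lambda+s\one$ for $\lambda$ bounded and $\operatorname{Re}s$ large. This gives the transversality once the rest is proved.

Let $F$ be non-archimedean. Split the sum \eqref{cartan} according to which $x_k$ are small and to the residues of the others modulo a large integer. We obtain finitely many series
\[
\sum_{y}\Big\langle\prod_k(b_kT_{k,\lambda})^{y_k}v_\lambda,w_\lambda\Big\rangle .
\]
Here the $b_k$ are constants, and $v_\lambda,w_\lambda$ are polynomial in the $q_F^{\pm\lambda_i}$. The operator $T_{k,\lambda}$ is $e\pi_\lambda(z_k)e$, where $z_k$ is a contracting central element of $M_{\{k\}}$ and $e$ is the idempotent of a small subgroup with an Iwahori factorization. The $T_{k,\lambda}$ commute and have finite rank. Their non-zero eigenvalues are exponents of Jacquet modules \cite[Section 4]{Ca}, hence constants times monomials in the $q_F^{-\lambda_i}$. Summing the geometric series proves the claim.

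Let $F$ be archimedean. Embed $\pi_\lambda$ in a principal series induced from a finite-dimensional representation of a minimal parabolic subgroup $P_{\min}$, independently of $\lambda$. Lift $w$ to the dual principal series. The matrix coefficient is then $\int_K\langle v_\lambda(kh),w(k)\rangle dk$.

Use a partition of unity on $P_{\min}\bs G$ subordinate to translates of the big cell. On each translate the Bruhat components of $kh$ are rational functions. So $Z_\pi$ is a finite sum of integrals over $K\times B$, whose integrands are products of three kinds of factors:
\begin{itemize}
\item rational functions and their signs;
\item powers of absolute values of rational functions, with exponents affine in $\lambda$ and of real linear part;
\item a smooth compactly supported function of $(k,h,P_{\min}kh)$, entire in $\lambda$ and continuous in $(v,w)$.
\end{itemize}
By resolution of singularities we may assume that the map to $P_{\min}\bs G$ is regular and that all divisors have normal crossings. As in \cite{At}, the claim then follows from the continuation of the distributions $\prod|y_i|^{z_i}$ and of their odd analogues.
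\end{proof}

\subsection{Residues}
Call a non-empty set $I$ \emph{critical} if $N_I$ is admissible and $\omega_I\chi^{-1}$ has finite order on $\Lambda$. Here $\chi$ denotes the character of $H_{N_I}$.

\begin{proposition}\label{residue}
Let $\pi$ be in general position, with at most one critical set. Put $Z(s)=Z_\pi(\frac s2\one;v,w,\Phi)$.
\begin{enumerate}
\item If there is no critical set, then $Z(s)$ is regular at $0$. Otherwise it has at most a simple pole there.
\item If the critical set is $\{1,\dots,r\}$, the residue is $\Phi(0)R_\pi(v,w)$. The form $R_\pi$ is independent of $\Phi$, and is $\chi$-equivariant in $v$ and $\chi^{-1}$-equivariant in $w$ under $H$.
\item Suppose the critical set $I$ is proper, and realize $\pi$ as in (C2). For $K$-finite $v,w$ the residue is
\begin{equation}\label{resformula}
\kappa\int_{K_H\times K_H}\big(R_{\pi_I}\otimes Z_{\pi_{I^c}}(0;\cdot,\cdot,\Phi_{k_1,k_2})\big)\big(v(k_2),(\mathcal Jw)(k_1)\big)\,\chi(k_1k_2^{-1})\,dk .
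\end{equation}
Here $\Phi_{k_1,k_2}(y)=\Phi(k_1^{-1}\diag(0,y)k_2)$, and $\kappa>0$ depends only on the measures.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{mero} we may assume that $v,w$ are $K$-finite. By \eqref{cartan}, $Z(s)$ is a sum, over the orderings, of values $\hat u(sm)$ of Laplace transforms
\[
\hat u(t)=\int u(x)e^{-\langle t,x\rangle}dx,\qquad m\in\R_{>0}^l .
\]
Each variable runs over a half-line, because $\Phi$ has compact support. The function $u$ is the integral over $K_H\times K_H$ of $\varrho(x)\,\tilde c_\emptyset(x)\,(\chi^{-1}\Phi)(k_1^{-1}\ba(x)k_2)$, where $c$ is the matrix coefficient of $\pi(k_2)v$ and $\pi^\vee(k_1)w$.

Define $u_A$ by replacing $\tilde c_\emptyset$ by $\tilde c_A$, and $\varrho$ and $\Phi$ by their limits as $x_k\to\infty$ for $k\in A$. The $u_A$ satisfy the estimates of (C1). By (C2), $u_A$ is a combination of finitely many unitary characters in the variables $x_A$, with coefficients depending on the other variables. The trivial character in $x_k$ can occur only if $V_{\le k}$ is free over $E$ and has dimension $N_I$ for a critical $I$.

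Put $u^A=\sum_{A'\supset A}(-1)^{|A'\setminus A|}u_{A'}$. Then
\[
u=\sum_Au^A,\qquad u_{\{k\}}=\sum_{A\ni k}u^A .
\]
Grouping the terms in pairs gives $u^A\ll(1+|x|)^Ce^{-\epsilon x_k}$ for every $k\notin A$. So the coefficients of the characters of $x_A$ in $u^A$ decay exponentially in the remaining variables.

It follows that $\hat u(t)$ extends to a neighbourhood of $0$, with at most a simple pole along $t_k=0$ for the one index $k$ that may carry the trivial character. This proves (1). Moreover the residue of $\hat u(sm)$ is $\hat u^0(0)/m_k$. Here $u^0$ is the coefficient of the trivial character of $x_k$ in $u_{\{k\}}$, and $\hat u^0$ is its continued Laplace transform in the other variables.

In case (2) we have $k=l$, and $u^0$ depends on $\Phi$ only through the factor $\Phi(0)$. Translating $v$ or $w$ by $h\in H$ amounts to translating $\Phi$ and multiplying $Z(s)$ by $(\chi\nu^{-s/2})(h)^{\pm1}$. This gives the equivariance.

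In case (3), only the $\rho$-component of $c_{\{k\}}$ contributes to $u^0$. We have
\[
\ba(x)=\diag\big(\ba(x_1,\dots,x_{k-1},y),\ \ba(x_{k+1},\dots,x_l)\big),\qquad y=x_k+\dots+x_l .
\]
In $u_{\{k\}}$ the variable $x_k$ enters only through $y$, so $u^0$ is obtained by taking the trivial character in $y$. For fixed $k_1,k_2$, it is therefore a finite sum of products of a function of $x_1,\dots,x_{k-1}$ and a function of $x_{k+1},\dots,x_l$. Sum over the orderings of the two groups of summands. The first factor gives $R_{\pi_I}$, by case (2), and the second gives $Z_{\pi_{I^c}}(0)$, which is regular by (1). The possible free subspaces $V_{\le k}$ are conjugate under $K_H$ and contribute equally. With (C2) this gives \eqref{resformula}.
\end{proof}

We will use \eqref{resformula} together with the following remark. Let $\beta$ be a bilinear form on $\rho\times\rho^\vee$ with the equivariance of $R_\pi$ under $H\cap M_{\{k\}}$. Then
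\begin{equation}\label{rank}
(v,w')\mapsto\int_{K_H\times K_H}\beta(v(k_2),w'(k_1))\chi(k_1k_2^{-1})\,dk\quad\text{has the same rank as }\beta
\end{equation}
on $\Ind_P^G\rho\times\Ind_{\bar P}^G\rho^\vee$. Indeed, the $K_H$-orbit of the base point of $P\bs G$ is closed, so sections extend from it. Hence the image of $v\mapsto\int_{K_H}\chi(k)^{-1}v(k)\,dk$ contains every $K\cap M_{\{k\}}$-finite vector on which $K_H\cap M_{\{k\}}$ acts by $\chi$. The same holds for $\bar P$.

\subsection{Poles}
Call a discrete series $\delta$ \emph{effective} if it is critical and $R_\delta\ne0$. Effective discrete series are distinguished, and we prove the converse in Section \ref{plancherel}.

For a tempered $\pi$, let $\mathcal L(\pi)$ consist of the linear forms $\lambda_i$ with $\sigma_i$ effective, and the forms $\lambda_i+\lambda_j$ with $i<j$ and $\sigma_j\simeq\sigma_i^*$.

\begin{proposition}\label{poles}
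The function $Y_\pi(\lambda)=Z_\pi(\lambda)\prod_{z\in\mathcal L(\pi)}z(\lambda)$ is holomorphic near $0$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be a polar hyperplane through $0$. It has a real direction and is transversal to $\one$. So for almost all $\lambda\in\mathcal H\cap i\R^r$, the representation $\pi_\lambda$ is in general position and has at most one critical set. For almost all such $\lambda$, the order of the pole along $\mathcal H$ is that of $Z_\pi(\lambda+s\one)$ at $s=0$.

By Proposition \ref{residue} the pole is simple, and $\mathcal H$ has an equation $\sum_{i\in I}N_i\lambda_i=0$. Moreover $R_{(\pi_\lambda)_I}\ne0$ for $\lambda$ in a subset of positive measure. If $I=\{i\}$, then $\sigma_i$ is effective. Otherwise Lemma \ref{generic} gives $I=\{i,j\}$ and $\sigma_j\simeq\sigma_i^*$.
\end{proof}

\begin{proposition}\label{selfdual}
If $\delta$ is effective, then $\delta\simeq\delta^*$ and $R_\delta$ has rank one.
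\end{proposition}

\begin{proof}
Take $\pi=\delta\times\delta$ and $\Phi(0)=1$. By Proposition \ref{poles}, the form
\[
Y(\lambda)=\lambda_1\lambda_2(\lambda_1+\lambda_2)Z_\pi(\lambda)
\]
is holomorphic near $0$. It vanishes at $0$ if $\delta\not\simeq\delta^*$.

On the line $\lambda_1=0$, the form $Y$ is a non-zero constant times $\lambda_2^2$ times \eqref{resformula}, with $I=\{1\}$. Let $\lambda_2\to0$. Then $\lambda_2Z_{\delta\nu^{\lambda_2}}(0)$ tends to $\frac12R_\delta$, and $\lambda_2\mathcal J$ tends to an invertible operator. By \eqref{rank}, $Y(0)$ has rank $(\operatorname{rank}R_\delta)^2$. In particular $Y(0)\ne0$, so $\delta\simeq\delta^*$.

At almost every imaginary point of the line $\lambda_1+\lambda_2=0$, the form $Y(\lambda)$ is a multiple of $R_{\pi_\lambda}$. This has rank at most one by Lemma \ref{generic}. By continuity $Y(0)$ has rank at most one.
\end{proof}

Until Lemma \ref{L2}, the set $\T$ is defined with ``effective'' in place of ``distinguished''. We identify $\pi^\vee$ with $\bar\pi$.

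\begin{proposition}\label{alpha}
For $\pi\in\T$, the limit $\alpha_\pi$ exists and equals $2^bY_\pi(0)$. It does not depend on $\Phi$ and is $H$-equivariant in each variable. Its rank is the product of the ranks of the forms $\alpha_{\tau_i\times\tau_i^*}$, and so is at most one for almost all $\pi$.
\end{proposition}

\begin{proof}
By Proposition \ref{selfdual}, $\mathcal L(\pi)$ consists of one form for each pair $\tau_i\times\tau_i^*$ and one for each $\delta_j$. At $\frac s2\one$ their product is $2^{-b}s^{a+b}$. This proves the first assertion.

We show by induction on $a+b$ that $Y_\pi(0)$ is $\Phi(0)$ times a form of the stated rank. For $a+b=1$ this follows from Proposition \ref{residue}(2), by continuity, and from Proposition \ref{selfdual}.

In general, let $I$ index one pair or one $\delta_j$. On the corresponding hyperplane, \eqref{resformula} expresses $Y_\pi$ in terms of $Y_{\pi_I}\otimes Y_{\pi_{I^c}}$ and $\mathcal J$, for almost all imaginary $\lambda$. The blocks are distinct, so $\mathcal J$ is regular and invertible at $0$. The identity therefore holds at $0$. Since $\Phi_{k_1,k_2}(0)=\Phi(0)$, the induction hypothesis and \eqref{rank} give the claim.

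Equivariance follows as in Proposition \ref{residue}(2). The last assertion follows from Lemma \ref{generic}.
\end{proof}

\section{Spectral limit}\label{limit}

\begin{lemma}\label{euclid}
Let $y,z_1,\dots,z_m$ be real linear forms on $\C^r$, with $z_j(\one)>0$. For $\zeta\in C_c^\infty(i\R^r)$ and $T>0$, the limit
\[
A_T(\zeta)=\lim_{s\to0^+}\int_{i\R^r}\zeta(\lambda)e^{Ty(\lambda)}\prod_jz_j(\lambda+s\one)^{-1}d\lambda
\]
exists and defines a distribution.
\begin{enumerate}
\item As $T\to\infty$, $A_T(\zeta)$ is a polynomial in $T$ plus $o(1)$. The constant term $A^0$ of this polynomial is a distribution, and $A^0(\zeta(\cdot/\epsilon))=\epsilon^{r-m}A^0(\zeta)$.
\item Suppose that the $z_j$ are linearly independent. If $y$ is not in their span, then $A_T(\zeta)\to0$. If $y=\sum b_jz_j$ with all $b_j>0$, then $A_T(\zeta)$ tends to the integral of $\zeta$ over $z_1=\dots=z_m=0$, for the quotient of $d\lambda$ by $\prod|dz_j|/2\pi$.
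\end{enumerate}
\end{lemma}

\begin{proof}
By partial fractions, $\prod z_j^{-1}$ is a linear combination of products $\prod_{j\in J}z_j^{-m_j}$, where the $z_j$ with $j\in J$ are independent and $\sum m_j=m$. Consider one such product. Complete these $z_j$ to a system of coordinates, and let $(b_j)$ be the coordinates of $y$.

For $\operatorname{Re}z>0$ we have $z^{-m}=\int_0^\infty e^{-xz}x^{m-1}dx/(m-1)!$. So our term equals
\[
\int_{\R_{\geq0}^J}\hat\zeta(Tb-x)\prod_{j\in J}\frac{x_j^{m_j-1}}{(m_j-1)!}\,dx,
\qquad \hat\zeta(x)=\int\zeta(\lambda)e^{\langle x,z(\lambda)\rangle}d\lambda .
\]
The function $\hat\zeta$ is a Schwartz function. The term is thus $O(T^{-\infty})$ if $b_j<0$ for some $j\in J$, or if $b_j\neq0$ for some $j\notin J$.

In the other cases we may extend the integration to $\R$ in each variable with $b_j>0$, with an error $O(T^{-\infty})$. After the substitution $x\mapsto x+Tb$, the result is a polynomial in $T$. Its constant term is the integral of $\hat\zeta(-x)$ against a homogeneous polynomial over a cone, and this gives (1). Fourier inversion gives (2).
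\end{proof}

Put $f_1^*(g)=\overline{f_1(g^{-1})}$ and $\mathcal P(f)=\int_Hf\chi^{-1}$. Then $\mathcal P(f_1*f_1^*)=\|\varphi_{f_1}\|^2$ for $f_1\in C_c^\infty(G)$. By continuity, $\mathcal P(f_1*f_1^*)\ge0$ for all $f_1\in\mathcal C(G)$. We regard $\alpha_\pi$ as a linear form on matrix coefficients.

\begin{proposition}\label{speclimit}
Let $f=f_1*f_1^*$, with $f_1\in C_c^\infty(G)$ $K$-finite. Then $\alpha_\pi(f_\pi)\ge0$ for $\pi\in\T$, and
\[
\mathcal P(f)=\int_\T\alpha_\pi(f_\pi)\,2^{-b}\mu_G(\pi)\,d\pi .
\]
\end{proposition}

\begin{proof}
\emph{The spectral measure.} Put $\mathfrak m(\zeta)=\mathcal P(f_\zeta)$. For real $\zeta$ we have $f_{\zeta^2}=(f_1)_\zeta*(f_1)_\zeta^*$, so $\mathfrak m(\zeta^2)\ge0$. If $\zeta\geq0$ and $\zeta_0$ is real and equal to $1$ on its support, then $\zeta+\epsilon\zeta_0^2$ is the square of a smooth function. Hence $\mathfrak m$ is a positive measure on $\Temp(G)$, and its total mass is $\mathcal P(f)$.

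Fix $\pi\in\Temp(G)$ and $\Phi$ with $\Phi(0)=1$. Let $\zeta$ be supported near $\pi$, and view it as a $W_\pi$-invariant function of $\lambda$. By dominated convergence,
\[
\mathfrak m(\zeta)=\lim_{t\to0}\ \lim_{s\to0^+}\int_Hf_\zeta(h)\chi(h)^{-1}\Phi(th)\nu(h)^{s}dh,\qquad t\in\Lambda .
\]
For $s>0$ we may insert the definition of $f_\zeta$ and exchange the two integrals, since $f_{\pi_\lambda}\ll\Xi$ uniformly.

The function $f_{\pi_\lambda}$ is a finite combination, with smooth coefficients, of matrix coefficients of fixed $K$-finite vectors. Let $Y(\lambda)$ be the corresponding combination of the functions $Y_\pi(\lambda)$ of Proposition \ref{poles}. Put $|t|=e^{-T}$ and $y(\lambda)=d\sum N_i\lambda_i$. After the substitution $h\mapsto t^{-1}h$ we obtain
\begin{equation}\label{local}
\mathfrak m(\zeta)=\frac1{|W_\pi|}\lim_{t\to0}\ (\omega_\pi^{-1}\chi)(t)\;A_T\big(\zeta(\lambda)Y(\lambda)\mu_G(\pi_\lambda)\big),
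\end{equation}
where $A_T$ is formed with $y$ and the forms in $\mathcal L(\pi)$.

\emph{Points with distinct blocks.} By Proposition \ref{selfdual}, the forms in $\mathcal L(\pi)$ involve disjoint sets of variables. If $\pi\notin\T$, some variable occurs in none of them. Lemma \ref{euclid}(2) then shows that $\mathfrak m$ vanishes near $\pi$.

If $\pi\in\T$, then $\omega_\pi=\chi$ on the centre, and $y$ is a positive combination of the forms in $\mathcal L(\pi)$. Their common kernel is the germ of $\T$ at $\pi$. By Lemma \ref{euclid}(2) and Proposition \ref{alpha}, $\mathfrak m$ equals $\alpha_\pi(f_\pi)2^{-b}\mu_G(\pi)d\pi$ there. This density is continuous, hence non-negative.

\emph{Points with a repeated block.} It remains to show that these form a null set. Let $\pi$ be such a point. Take $\zeta\geq 0$ equal to $1$ near $0$, and apply \eqref{local} to $\zeta(\cdot/\epsilon)$. The limit exists, so the polynomial in Lemma \ref{euclid}(1) is constant. By homogeneity and \eqref{mu}, the ball of radius $\epsilon$ around $\pi$ has measure $O(\epsilon^{e})$, where
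\[
e=r-|\mathcal L(\pi)|+2\,\#\{i<j:\sigma_i\simeq\sigma_j\}.
\]
We compute $e$ class by class.
\begin{itemize}
\item Let $\tau\not\simeq\tau^*$ occur with multiplicities $m$ and $m'$, not both zero. Neither is effective, so together they contribute $m^2+m'^2-mm'$. This is at least $1$, and at least $3$ if $\max(m,m')\ge2$.
\item Let $\delta\simeq\delta^*$ occur with multiplicity $m$. It contributes at least $m-\binom m2-m+m(m-1)=\binom m2$.
\end{itemize}
Let $\Sigma$ be the subspace on which all the relations $\sigma_i\simeq\sigma_j$ and $\sigma_i\simeq\sigma_j^*$, including those with $i=j$, persist. Its dimension is the number of classes of the first kind. Since some block is repeated, $e\ge\dim\Sigma+1$.

In a small chart only finitely many subspaces $\Sigma$ occur. Fix one of them and an integer $C$. Consider the points of $\Sigma$ around which every ball of radius $\epsilon<1/C$ has measure at most $C\epsilon^{\dim\Sigma+1}$. They can be covered by $O(\epsilon^{-\dim\Sigma})$ such balls, so they form a null set. Taking the union over $\Sigma$ and $C$, and then over countably many charts, finishes the proof.
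\end{proof}

\section{Plancherel formulas}\label{plancherel}

\subsection{Explicit Plancherel formula on $H\bs G$}
By polarization, Proposition \ref{speclimit} gives the identity of Theorem \ref{thm2}(2). It also shows that $\alpha_\pi$ is positive semi-definite. By Proposition \ref{alpha} we may write $\alpha_\pi=\ell_\pi\otimes\bar\ell_\pi$ for almost all $\pi$, where $\ell_\pi\in\Hom_H(\pi,\chi)$ might be zero.

Define $p_\pi(f)\in\pi$ by $(v,p_\pi(f))=\ell_\pi(\pi(\bar f)v)$. Then $\varphi_f\mapsto(p_\pi(f))_\pi$ extends to an equivariant isometry
\begin{equation}\label{embed}
L^2(H\bs G,\chi)\longrightarrow\int^\oplus_\T\pi\ 2^{-b}\mu_G(\pi)\,d\pi .
\end{equation}
The elements of $\T$ are irreducible and pairwise inequivalent. So the image is the direct integral over a measurable subset, and this subset is $\{\pi:\alpha_\pi\ne0\}$ up to a null set.

\begin{lemma}\label{nonzero}
We have $\alpha_\pi\ne0$ for almost all $\pi\in\T$.
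\end{lemma}

\begin{proof}
By Proposition \ref{alpha} it suffices to treat the pairs $\tau\times\tau^*$ on $G_{2k}$. The form $\alpha_\pi$ is analytic along $\T$. Suppose that it vanishes near some $\pi_0=\tau\times\tau^*\in\T$. By \eqref{embed}, a suitable wave packet acts by zero on $L^2(H\bs G,\chi)$ but not on $\pi_0$. So it is enough to show that $\pi_0$ is weakly contained in $L^2(H\bs G,\chi)$.

Write $V=W\oplus\iota W$. Conjugating $H$ by $\diag(t,1)$, with $t\in F^\times$, gives the group $H_t$ of invertible matrices
\[
\begin{pmatrix}x&t^2\iota^2y\\y&x\end{pmatrix},\qquad x,y\in M_k(D),
\]
with the character $\chi(x+t\iota y)$ and the Haar measure $\nu^{-kd}dx\,dy$. As $t\to0$, the integral of $f\in C_c(G)$ against the inverse of this character tends to its integral against $\eta(x)^{-1}$ over the group $H_0$ obtained by setting $t=0$. Hence $L^2(H_0\bs G,\eta)$ is weakly contained in $L^2(H\bs G,\chi)$.

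By induction in stages and the Plancherel formula of $G_k$, the space $L^2(H_0\bs G,\eta)$ is $\int^\oplus\tau\times\tau^*\,d\mu_{G_k}(\tau)$. It weakly contains $\pi_0$.
\end{proof}

This proves Theorem \ref{thm2} with ``effective'' in place of ``distinguished''. In particular, a discrete series of $G$ occurs in $L^2(H\bs G,\chi)$ exactly when it is effective, and then it occurs once. The next lemma, whose proof follows the idea of Kato and Takano \cite{KT}, removes the difference between the two notions.

\begin{lemma}\label{L2}
Let $F$ be non-archimedean, and let $(R,\xi)$ be $(H,\chi)$ or $(S,\theta)$. Let $\delta$ be a discrete series, $\ell\in\Hom_R(\delta,\xi)$ and $v\in\delta$. Then $\varphi(g)=\ell(\delta(g)v)$ lies in $L^2(R\bs G,\xi)$.
\end{lemma}

\begin{proof}
We claim that the support of $\varphi$ lies in finitely many sets $RA^+\Omega$ with the following properties. The set $\Omega$ is compact. The set $A^+$ lies in a split torus of a parabolic subgroup $P$ such that $RP$ is open. Conjugation by $a^{-1}$, for $a\in A^+$, does not expand $P$.

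For $R=H$ this is the polar decomposition \cite{BO,DS}, with each torus cut into chambers. For $R=S$, the Iwasawa and Cartan decompositions reduce us to the elements $\diag(a,1)$ with $a$ diagonal and $|a_1|\le\dots\le|a_k|$. By $\psi$-equivariance, $\varphi$ vanishes when $a_k$ is large. After enlarging $\Omega$ we may assume $|a_k|\le1$. We take for $P$ the group of block lower triangular matrices whose first diagonal block is lower triangular and whose second is upper triangular.

Translating $v$, it is now enough to integrate over $RA^+K_1$, where $K_1$ is an open compact subgroup fixing $v$. Choose an open compact subgroup $K_0$ inside the neighbourhood
\[
\ker\xi\cdot\Big(P\cap\bigcap_{a\in A^+}aK_1a^{-1}\Big)
\]
of the identity; we may shrink $K_0$ so that it lies in the product of the second factor with any neighbourhood of $1$ in $R$ on which $\xi$ is trivial. Then $\varphi$ is constant on each $K_0aK_1$. On their union it therefore agrees with the matrix coefficient of $v$ and of the $K_0$-average of $\ell$. This union is stable under left translation by $K_0\cap R$ and maps onto $R\bs RA^+K_1$. So the square-integrability of $\varphi$ follows from that of the matrix coefficient modulo the centre.
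\end{proof}

\begin{proof}[Proof of Theorems \ref{thm2} and \ref{thm3}(1)]
Let $F$ be non-archimedean. By Lemma \ref{L2}, $\dim\Hom_H(\delta,\chi)$ is the multiplicity of $\delta$ in $L^2(H\bs G,\chi)$. So it is at most one, and distinguished means effective. Proposition \ref{selfdual} gives $\delta\simeq\delta^*$.

In the archimedean case, discrete series with $N$ admissible exist only for $F=\R$ and $Nd=2$. If $E=\C$, then $H$ is compact modulo the centre, and a distinguished $\delta$ occurs in $L^2(H\bs G,\chi)$. If $E$ is split, then $G=GL_2(\R)$ and a distinguished $\delta$ has central character $\eta$. Its Whittaker functions are square-integrable, so it occurs in $L^2(S\bs G,\theta)$. By Lemma \ref{unfold} below, this space is $L^2(H\bs G,\chi)$. In both cases distinguished means effective.
\end{proof}

\subsection{Abstract Plancherel formula on $G_p\times G_q\bs G_{p+q}$}
The following lemma is an instance of unfolding \cite[Section 9.5]{SV}. The case $D=F$, $p=q$ with trivial characters is in \cite{Du}; see also \cite{GG}.

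\begin{lemma}\label{unfold}
Let $p\le q$ and $\eta=\chi_1\chi_2$. Then
\[
L^2(G_p\times G_q\bs G_{p+q},\chi_1\otimes\chi_2)\simeq L^2(S_p\bs G_{2p},\theta)\times\chi_2,
\]
where the right side is unitarily induced from $G_{2p}\times G_{q-p}$.
\end{lemma}

\begin{proof}
Let $L=G_p\times G_q$, and let $P=LU$ be the standard parabolic subgroup. The representation $\Ind_L^P(\chi_1\otimes\chi_2)$ is realized on $L^2(U)$. The Fourier transform identifies this space with $L^2(M_{q\times p}(D))$, on which $U$ acts by characters.

The matrices of rank $p$ form one $L$-orbit, whose complement is null. Take the base point $\binom{1}{0}$. By Mackey's theory our representation is induced from the group of matrices
\[
\begin{pmatrix}g&Xg&*\\0&g&*\\0&0&h\end{pmatrix},\qquad g\in G_p,\ h\in G_{q-p},
\]
with the character $\chi_1(g)\chi_2(g)\chi_2(h)\psi(\operatorname{Trd}X)$. Now induce to $G_{p+q}$ through the parabolic subgroup of type $(2p,q-p)$.
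\end{proof}

\begin{proof}[Proof of Theorems \ref{thm3}(2) and \ref{thm1}]
Take $E=F\times F$ and $\chi=(\chi_1,\chi_2)$. The admissible integers are then the even ones. Let $\delta$ be a discrete series of $G_{2k}$. By Lemma \ref{unfold} with $p=q=k$, it is distinguished exactly when it occurs in $L^2(S_k\bs G_{2k},\theta)$.

Let $F$ be non-archimedean. By Lemma \ref{L2}, this condition means $\Hom_S(\delta,\theta)\neq0$. Beuzart-Plessis and Wan \cite{BW} proved that, for discrete series and any $\eta$, the dimension of this space is unchanged by the Jacquet--Langlands transfer to $GL_{2kd}(F)$. By Proposition \ref{shalika}, it is non-zero exactly when $\phi_\delta$ is $\eta$-symplectic. This proves Theorem \ref{thm3}(2).

In the archimedean case only $GL_2(\R)$ arises. There both conditions say that the central character of $\delta$ is $\eta$.

So the sets $\T$ of Theorems \ref{thm1} and \ref{thm2} coincide. Theorem \ref{thm2} and Lemma \ref{unfold} give
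\[
L^2(S_p\bs G_{2p},\theta)\simeq\int^\oplus_\T\pi\,d\pi .
\]
Unitary induction commutes with direct integrals, so a last application of Lemma \ref{unfold} proves Theorem \ref{thm1}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ar} J. Arthur, \emph{A local trace formula}, Publ. Math. IH\'ES 73 (1991).
\bibitem{At} M. F. Atiyah, \emph{Resolution of singularities and division of distributions}, Comm. Pure Appl. Math. 23 (1970).
\bibitem{AP} A.-M. Aubert and R. Plymen, \emph{Plancherel measure for $GL(n,F)$ and $GL(m,D)$: explicit formulas and Bernstein decomposition}, J. Number Theory 112 (2005).
\bibitem{Ba} A. I. Badulescu, \emph{Un r\'esultat d'irr\'eductibilit\'e en caract\'eristique non nulle}, Tohoku Math. J. 56 (2004).
\bibitem{BS} E. P. van den Ban and H. Schlichtkrull, \emph{The Plancherel decomposition for a reductive symmetric space I, II}, Invent. Math. 161 (2005).
\bibitem{BO} Y. Benoist and H. Oh, \emph{Polar decomposition for $p$-adic symmetric spaces}, IMRN (2007).
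\bibitem{BZ} I. N. Bernstein and A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. ENS 10 (1977).
\bibitem{BP} R. Beuzart-Plessis, \emph{Plancherel formula for $GL_n(F)\backslash GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
\bibitem{BW} R. Beuzart-Plessis and C. Wan, \emph{A local trace formula for the generalized Shalika model}, Duke Math. J. 168 (2019).
\bibitem{BM} P. Broussous and N. Matringe, \emph{Multiplicity one for pairs of Prasad--Takloo-Bighash type}, IMRN (2021).
\bibitem{Br} F. Bruhat, \emph{Sur les repr\'esentations induites des groupes de Lie}, Bull. SMF 84 (1956).
\bibitem{Ca} W. Casselman, \emph{Introduction to the theory of admissible representations of $p$-adic reductive groups}, notes, 1995.
\bibitem{DKV} P. Deligne, D. Kazhdan and M.-F. Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
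\bibitem{De1} P. Delorme, \emph{Formule de Plancherel pour les espaces sym\'etriques r\'eductifs}, Ann. of Math. 147 (1998).
\bibitem{De2} P. Delorme, \emph{Neighborhoods at infinity and the Plancherel formula for a reductive $p$-adic symmetric space}, Math. Ann. 370 (2018).
\bibitem{DS} P. Delorme and V. S\'echerre, \emph{An analogue of the Cartan decomposition for $p$-adic symmetric spaces of split $p$-adic reductive groups}, Pacific J. Math. 251 (2011).
\bibitem{Du} N. Duhamel, \emph{Formule de Plancherel sur $GL_n\times GL_n\backslash GL_{2n}$}, arXiv:1912.08497.
\bibitem{GG} W. T. Gan and R. Gomez, \emph{A conjecture of Sakellaridis--Venkatesh on the unitary spectrum of spherical varieties}, Progr. Math. 257 (2014).
\bibitem{HC} Harish-Chandra, \emph{Harmonic analysis on real reductive groups I, II, III}, J. Funct. Anal. 19 (1975), Invent. Math. 36 (1976), Ann. of Math. 104 (1976).
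\bibitem{HW} A. G. Helminck and S. P. Wang, \emph{On rationality properties of involutions of reductive groups}, Adv. Math. 99 (1993).
\bibitem{HII} K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008).
\bibitem{JS} H. Jacquet and J. Shalika, \emph{Exterior square $L$-functions}, in Automorphic forms, Shimura varieties, and $L$-functions II, Academic Press, 1990.
\bibitem{JLST} D. Jiang, D. Liu, B. Sun and F. Tian, \emph{Local Jacquet--Shalika integrals and modifying factors}, arXiv:2609.05220.
\bibitem{KT} S. Kato and K. Takano, \emph{Square integrability of representations on $p$-adic symmetric spaces}, J. Funct. Anal. 258 (2010).
\bibitem{Ke} P. K. Kewat, \emph{The local exterior square $L$-function: holomorphy, non-vanishing and Shalika functionals}, J. Algebra 347 (2011).
\bibitem{LLX} Y. Li, H. Lu and J. Xiao, \emph{Uniqueness of twisted linear periods}, arXiv:2610.26983.
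\bibitem{Lu} H. Lu, \emph{Multiplicity one for the pair $(GL_n(D),GL_n(E))$}, Transform. Groups 28 (2023).
\bibitem{Ma} N. Matringe, \emph{Linear and Shalika local periods for the mirabolic group, and some consequences}, J. Number Theory 138 (2014).
\bibitem{MOY} N. Matringe, O. Offen and C. Yang, \emph{On local intertwining periods}, J. Funct. Anal. 286 (2024).
\bibitem{Of} O. Offen, \emph{On parabolic induction associated with a $p$-adic symmetric space}, J. Number Theory 170 (2017).
\bibitem{PT} D. Prasad and R. Takloo-Bighash, \emph{Bessel models for $GSp(4)$}, J. reine angew. Math. 655 (2011).
\bibitem{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).
\bibitem{Se} V. S\'echerre, \emph{Repr\'esentations cuspidales de $GL(r,D)$ distingu\'ees par une involution int\'erieure}, arXiv:2005.05615.
\bibitem{Sh} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
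\bibitem{She} D. She, \emph{Local Langlands correspondence for the twisted exterior and symmetric square $\epsilon$-factors of $GL_n$}, Manuscripta Math. 173 (2024).
\bibitem{SX} M. Suzuki and H. Xue, \emph{Linear intertwining periods and epsilon dichotomy for linear models}, Math. Ann. 388 (2024).
\bibitem{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\bibitem{Xu} H. Xue, \emph{Epsilon dichotomy for linear models}, Algebra Number Theory 15 (2021).
\bibitem{Ze} A. V. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. ENS 13 (1980).
\end{thebibliography}

\end{document}
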